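\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\eps{\varepsilon}
\def\pO{{\partial\Omega}}

\begin{document}

\title{The Pohozaev identity for general L\'evy operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Pohozaev identity, with a local boundary term, for generators of symmetric L\'evy processes,
\[Lu(x)=-\sum a_{ij}\partial_{ij}u+{\rm PV}\int_{\R^n}\bigl(u(x)-u(x+y)\bigr)\Pi(dy).\]
The operator need not have an order, and $\Pi$ need not be comparable to any model kernel. The domain is any bounded convex set, or any bounded $C^{1,1}$ domain if $L$ is rotation invariant.

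Assuming only that the heat kernel of $L$ is a function, we determine the boundary behavior of solutions and prove a Hopf lemma and an integration by parts formula. The identity for dilations needs in addition that the symbol satisfy $|\xi\cdot\nabla\psi|\le C(1+\psi)$. The proofs rest on a formula for the expected perimeter of the intersection of the translates of a domain along a random walk.
\end{abstract}

\maketitle

\section{Introduction and results}

This paper establishes the Pohozaev identity for the problem
\begin{equation}\label{pb}
\left\{\begin{array}{rcll}Lu&=&f(x,u)&\text{in }\Omega\\ u&=&0&\text{in }\R^n\setminus\Omega,\end{array}\right.
\end{equation}
where $\Omega$ is a bounded domain and
\begin{equation}\label{L}
Lu(x)=-\sum_{i,j}a_{ij}\partial_{ij}u+{\rm PV}\int_{\R^n}\bigl(u(x)-u(x+y)\bigr)\Pi(dy).
\end{equation}
Here $(a_{ij})$ is a constant nonnegative symmetric matrix, and $\Pi$ is an even nonnegative measure with $\int\min(1,|y|^2)\,\Pi(dy)<\infty$. The symbol of $L$ is
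\[\psi(\xi)=\sum_{i,j} a_{ij}\xi_i\xi_j+\int_{\R^n}\bigl(1-\cos(\xi\cdot y)\bigr)\Pi(dy).\]
Our standing assumption is qualitative:
\begin{equation}\label{AC}
\text{for each $t>0$, the operator $e^{-tL}$ is the convolution with some }p_t\in L^1(\R^n).
\end{equation}
It holds whenever $(a_{ij})$ is positive definite. It also holds whenever $\Pi=K(y)dy$ with $K\notin L^1$; see \cite[Theorem 27.7]{Sato}.

For $L=-\Delta$ the identity is due to Pohozaev \cite{P}. For $L=(-\Delta)^s$ it was found by Ros-Oton and Serra \cite{RS-Poh} in $C^{1,1}$ domains. In their identity the normal derivative is replaced by $u/d^s$, where $d(x)={\rm dist}(x,\R^n\setminus\Omega)$. In \cite{RS-Non} they turned to operators \eqref{L} without a definite order. They pointed out that the boundary behavior needed for an identity was unknown for most such operators. They proved an inequality instead, for solutions in $W^{1,r}$ with $r>1$.

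The identity has since been obtained for anisotropic stable operators \cite{RSV}, classical pseudodifferential operators \cite{Grubb}, and $-\Delta+(-\Delta)^s$ \cite{Biswas}. See also \cite{DRSV} for nonsymmetric stable operators and \cite{DFW} for general vector fields. Very recently it was proved for the logarithmic Laplacian in strictly star-shaped $C^{1,1}$ domains \cite{Log}, and general $C^{1,1}$ domains were left open there. Each of these works treats operators with a prescribed singularity, and relies on a boundary regularity theory for them. For nonhomogeneous kernels, fine boundary estimates are known under scaling or comparability assumptions; see \cite{BGR,KKLL,RW}.

We show that no such theory is needed. We work in either of the following settings.
\begin{itemize}
\item[(H1)] $\Omega$ is bounded and convex.
\item[(H2)] $n\ge2$, $\Omega$ is a bounded $C^{1,1}$ domain, and $\psi$ is radial.
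\end{itemize}

We need some notation. Let $\mathcal E(u,v)=\int\psi\,\hat u\,\overline{\hat v}\,d\xi$, with the unitary Fourier transform. Let $H_\Omega$ be the space of $u\in L^2(\R^n)$ that vanish a.e.\ outside $\Omega$ and have $\mathcal E(u,u)<\infty$. By a solution of $Lu=g$ in $\Omega$ we always mean a function $u\in H_\Omega$ such that $\mathcal E(u,\varphi)=\int_\Omega g\varphi$ for all $\varphi\in H_\Omega$. For the nonlinearity we assume
\begin{equation}\label{f}
f\in C^{0,1}_{\rm loc}(\overline\Omega\times\R),\qquad F(x,t):=\int_0^tf(x,\tau)\,d\tau\in C^1(\Omega\times\R).
\end{equation}

For a unit vector $\nu$, let $V_\nu$ be the nondecreasing function on $[0,\infty)$ with $V_\nu(0)=0$ and
\begin{equation}\label{V}
\int_0^\infty e^{-\lambda t}\,dV_\nu(t)=\exp\left(-\frac1\pi\int_0^\infty\frac{\log\psi(\lambda\tau\nu)}{1+\tau^2}\,d\tau\right),\qquad\lambda>0.
\end{equation}
This is the renewal function of fluctuation theory \cite{KMR}. For $(-\Delta)^s$ it equals $t^s/\Gamma(1+s)$. At $z\in\pO$ we let $\nu=\nu(z)$ be the outer normal, and we denote by $\partial_Lu(z)$ the boundary value of $u/V_\nu$. Its existence and precise meaning are given in Theorem \ref{thB}.

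The identity contains the derivative of the energy under dilations. To make sense of this term we require
\begin{equation}\label{S}
|\xi\cdot\nabla\psi(\xi)|\le C\bigl(1+\psi(\xi)\bigr),
\end{equation}
meaning that $t\mapsto\log(1+\psi(e^t\xi))$ is Lipschitz uniformly in $\xi$. This holds for all kernels satisfying the monotonicity condition of \cite{RS-Non}, and for all rotation invariant operators if $n\ge3$; see Section \ref{examples}.

Our main result is the following.

\begin{thm}\label{thA}
Let $L$ satisfy \eqref{AC} and \eqref{S}, and let $f$ satisfy \eqref{f}. Assume {\rm(H1)} or {\rm(H2)}. Then every bounded solution of \eqref{pb} belongs to $C(\R^n)\cap W^{1,1}(\R^n)$ and satisfies
\begin{multline}\label{poh}
\int_\Omega\bigl\{2nF(x,u)+2x\cdot F_x(x,u)-nuf(x,u)\bigr\}dx+\int_{\R^n}(\xi\cdot\nabla\psi)\,|\hat u|^2d\xi\\
=\int_\pO(\partial_Lu)^2\,(x\cdot\nu)\,dS.
\end{multline}
\end{thm}

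The next theorem describes the boundary term. It does not use \eqref{S}. We call $\Omega$ \emph{uniformly convex} if each boundary point lies on a sphere of a fixed radius that encloses $\Omega$.

\begin{thm}\label{thB}
Let $L$ satisfy \eqref{AC}, and assume {\rm(H1)} or {\rm(H2)}. For $g\in L^\infty(\Omega)$, let $u$ be the solution of $Lu=g$ in $\Omega$. There is $\partial_Lu\in L^\infty(\pO)$, depending linearly on $u$, with the following properties.
\begin{itemize}
\item[(a)] We have $u\in C(\R^n)$, and $|u(z-t\nu)|\le C\|g\|_\infty V_\nu(t)$ for a.e.\ $z\in\pO$ and all $t>0$.
\item[(b)] Under {\rm(H1)}, if $g\ge0$ then
\[\partial_Lu(z)=\limsup_{\Omega\ni x\to z}\frac{u(x)}{V_\nu\bigl((z-x)\cdot\nu\bigr)}\qquad\text{for a.e. }z\in\pO.\]
\item[(c)] Under {\rm(H2)}, and also if $\Omega$ is $C^{1,1}$ and uniformly convex,
\[\lim_{r\to0}\frac1r\int_0^r\int_\pO\left|\frac{u(z-t\nu)}{V_\nu(t)}-\partial_Lu(z)\right|dS(z)\,dt=0.\]
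\item[(d)] If $g\ge0$ and $g\not\equiv0$, then $\partial_Lu>0$ a.e.\ on $\pO$.
\end{itemize}
\end{thm}

By linearity, each of (b) and (c) determines $\partial_Lu$. The proof shows that the average in $t$ can be dropped from (c) when the functions $V_\nu$ are regularly varying at $0$.

Theorem \ref{thA} will be deduced from two linear identities. The first is an integration by parts formula, which again needs only \eqref{AC}.

\begin{thm}\label{thC}
Let $L$ satisfy \eqref{AC}, and assume {\rm(H1)} or {\rm(H2)}. Let $u,v\in H_\Omega$ be such that $Lu,Lv\in W^{1,1}(\Omega)\cap L^\infty(\Omega)$. Then $u,v\in W^{1,1}(\R^n)$ and
\begin{equation}\label{ibp}
\int_\Omega\bigl(\partial_iu\,Lv+\partial_iv\,Lu\bigr)dx=-\int_\pO\partial_Lu\,\partial_Lv\,\nu_i\,dS.
\end{equation}
If \eqref{S} holds, then also
\begin{equation}\label{dil}
2\int_\Omega(x\cdot\nabla u)Lu\,dx=\int_{\R^n}(\xi\cdot\nabla\psi-n\psi)|\hat u|^2d\xi-\int_\pO(\partial_Lu)^2(x\cdot\nu)\,dS.
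\end{equation}
\end{thm}

We turn to nonexistence. Parts (a) and (b) below refine the scaling argument of \cite{RS-Non}, and dispense with the regularity of $u$ and of the kernel assumed there. Part (c) reaches the critical case for homogeneous operators, and it uses the boundary term.

\begin{cor}\label{cor}
Let $L$ satisfy \eqref{AC}, and assume that $\psi(\lambda\xi)\le\lambda^\sigma\psi(\xi)$ for all $\lambda\ge1$ and all $\xi$. Let $\Omega$ be bounded and star-shaped with respect to the origin. Let $f$ satisfy \eqref{f} and
\begin{equation}\label{crit}
\frac{n-\sigma}2\,tf(x,t)\ge nF(x,t)+x\cdot F_x(x,t)\qquad\text{in }\Omega\times\R.
\end{equation}
Then a bounded solution $u$ of \eqref{pb} vanishes identically in each of these cases:
\begin{itemize}
\item[(a)] the inequality \eqref{crit} is strict for $t\ne0$;
\item[(b)] $\xi\cdot\nabla\psi<\sigma\psi$ on a set of positive measure;
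\item[(c)] the hypotheses of Theorem \ref{thA} hold, and $f(x,u)\ge0$ in $\Omega$.
\end{itemize}
\end{cor}

Theorems \ref{thA}--\ref{thC} all come from one approximation result. We replace $L$ by the bounded operator $\eps^{-1}(I-e^{-\eps L})$. Solutions of the new problem jump across $\pO$. The jump is of size $\sqrt\eps$ \emph{for every operator $L$}, and its coefficient is the trace.

\begin{prop}\label{prop}
Let $L$ satisfy \eqref{AC}, and assume {\rm(H1)} or {\rm(H2)}. Let $g\in L^\infty(\Omega)$. For $\eps=2^{-j}$, let $u_\eps$ be the bounded solution of
\begin{equation}\label{disc}
u_\eps-p_\eps*u_\eps=\eps g\ \text{ in }\Omega,\qquad u_\eps=0\ \text{ in }\R^n\setminus\Omega.
\end{equation}
As $\eps\to0$, $u_\eps$ converges uniformly to the solution of $Lu=g$ in $\Omega$. Moreover, the functions
\[\gamma_\eps g:=\eps^{-1/2}\,(p_\eps*u_\eps)\big|_\pO\]
are bounded by $C\|g\|_\infty$ and converge in $L^1(\pO)$ to a limit $\gamma g$.
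\end{prop}

In the proofs we \emph{define} $\partial_Lu:=\gamma g$.

\begin{rem}
Two questions are not treated here. First, for homogeneous operators and the critical power, \eqref{poh} shows that a sign-changing solution has $\partial_Lu=0$ where $x\cdot\nu>0$. We do not claim that this forces $u\equiv0$.

Second, we do not consider nonradial symbols in nonconvex domains. For these, \cite{RSV,Grubb} give the identity for operators of order $2s$ with regular symbols. Some restriction is to be expected in that setting. For the degenerate operator $-\partial_{11}$ in the plane and $Lu=Lv=1$, the trace is half the length of the horizontal chord. One then checks that \eqref{ibp} fails for $i=2$ in a smooth domain where exactly one such chord splits in two.
\end{rem}

Section \ref{examples} lists some operators covered by these results, and Section \ref{sketch} explains the method. Proposition \ref{prop} is proved in Section \ref{sec4}. Section \ref{sec5} contains the proofs of the identities and of Corollary \ref{cor}. Theorem \ref{thB} is proved in Section \ref{sec6}.

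\section{Examples}\label{examples}

\begin{itemize}
\item[(i)] Let $\psi$ be homogeneous of degree $2s$ and positive on the unit sphere. Then $V_\nu(t)=t^s/(\Gamma(1+s)\sqrt{\psi(\nu)})$, and the boundary term takes the form found in \cite{RS-Poh,RSV}. Here the spectral measure is arbitrary, and the convex domain may have corners and edges.

\item[(ii)] The kernels of \cite{RS-Non} are those for which $K(y)|y|^{n+\sigma}$ is nondecreasing along rays. They satisfy \eqref{S}. Indeed, the nonlocal part of $\psi$ is a superposition of functions $m(\xi\cdot e)$, with $|e|=1$ and
\[m(t)=\int_a^\infty(1-\cos tr)\,r^{-1-\sigma}dr,\qquad a\ge0.\]
For $a=0$ we have $tm'=\sigma m$. For $a>0$ we have $tm'=\sigma m-a^{-\sigma}(1-\cos at)$ and $m\ge ca^{-\sigma}\min(1,a^2t^2)$.

\item[(iii)] If $n\ge3$, every radial symbol satisfies $|\xi\cdot\nabla\psi|\le2\psi$. Indeed, the one-dimensional marginal of the uniform measure on a sphere is a mixture of uniform measures on symmetric intervals. Hence the nonlocal part of $\psi$ is a superposition of functions $m(a|\xi|)$ with $m(t)=1-t^{-1}\sin t$, and $|tm'|<2m$ for $t>0$.

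Suppose that \eqref{AC} holds and $\Pi\neq0$. By Corollary \ref{cor}(b), the equation $Lu=|u|^{q-1}u$ then has no nontrivial bounded solution in a bounded star-shaped domain for $q\ge\frac{n+2}{n-2}$. No monotonicity of the kernel is required.

\item[(iv)] The logarithmic Laplacian can be written as $L_\Delta u=L_0u-J*u+\rho_nu$; see \cite{CW}. Here $L_0$ has kernel $c_n|y|^{-n}1_{B_1}$, $J=c_n|y|^{-n}1_{\R^n\setminus B_1}$, and $c_n=2/|S^{n-1}|$. The operator $L_0$ satisfies \eqref{AC} and \eqref{S}. A bounded solution of $L_\Delta u=f(x,u)$ is continuous by Theorem \ref{thB}, so $J*u\in C^1$. Thus Theorem \ref{thA} applies to $L_0$ with the nonlinearity $f(x,t)-\rho_nt+J*u(x)$. This gives the Pohozaev identity for $L_\Delta$ in every bounded $C^{1,1}$ domain, without the star-shapedness assumed in \cite{Log}.

\item[(v)] In convex domains the order may depend on the direction, as for $\sum_i(-\partial_{ii})^{s_i}$ with $s_i\in(0,1]$. It may also oscillate between $0$ and $2$ from one scale to the next. Formula \eqref{ibp} holds for every even L\'evy kernel $K\notin L^1$, however rough or sparse.

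\item[(vi)] For a bounded eigenfunction, \eqref{poh} becomes the Rellich formula
\[\int_\pO(\partial_Lu)^2(x\cdot\nu)\,dS=\int_{\R^n}(\xi\cdot\nabla\psi)|\hat u|^2d\xi.\]
In particular, $\partial_Lu\not\equiv0$ if $\xi\cdot\nabla\psi>0$ a.e.

\item[(vii)] Under (H2), the solution of $Lw=1$ in $\Omega$ satisfies $cV(d)\le w\le CV(d)$. The upper bound is Theorem \ref{thB}(a). The lower bound follows from parts (c) and (d) in a ball, and comparison. Such estimates for the mean exit time were proved in \cite{BGR} under additional hypotheses on the process.
\end{itemize}

\section{Sketch of the proof}\label{sketch}

For problem \eqref{disc} the identities are elementary. The gradient of $u_\eps$ has a singular part on $\pO$, and this produces the boundary term $\int_\pO(\gamma_\eps g)^2(x\cdot\nu)\,dS$. The difficulty is to pass to the limit in this quadratic term, since \eqref{AC} gives no estimate at small scales.

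Let $S_k$ be the random walk with step density $p_\eps$. Then $\gamma_\eps g(z)$ is a sum over the walks that start at $z$ and stay in $\Omega$. Stop the walk at an independent geometric time $N$, with $\eps N$ of order $1/\kappa$. By a theorem of Sparre Andersen, the probability of staying in a half-space up to time $N$ is exactly $\sqrt{\kappa\eps}$, whatever the operator. Write $\sqrt{\kappa\eps}\,q(z)$ for the probability of staying in $\Omega$. The key formula is
\begin{equation}\label{key}
\int_\pO q(z)^2\,dS(z)=\E\,\mathcal H^{n-1}\Bigl(\partial\bigcap_{k=0}^N(\Omega-S_k)\Bigr).
\end{equation}

For large $\kappa$ the walk moves little, so the right hand side is close to the area of $\pO$. If $\Omega$ is convex then $q\le1$, and we obtain $\|1-q\|_{L^1(\pO)}\le C\kappa^{-1/2}$ uniformly in $\eps$. If $L$ is rotation invariant, then $q$ is constant for a ball and for its complement, and \eqref{key} gives the same bound pointwise.

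We may therefore replace $\Omega$ by its tangent half-space up to time $N$. In a half-space the position of the walk at time $N$ has an explicit law, which converges as $\eps\to0$. This proves Proposition \ref{prop}. A second splitting of the walk identifies the limit with $u/V_\nu$.

The half-space facts (Lemmas \ref{half} and \ref{lemV}) belong to classical fluctuation theory and go back to Sparre Andersen, Spitzer and Baxter. See \cite[Chapters XII and XVIII]{Feller} and \cite{KMR}; we include the short proofs. The \emph{volume} of the intersection in \eqref{key} was used by Kac and Widom to study Szeg\H o asymptotics \cite{Kac,Widom}. Wiener--Hopf factorization of smooth symbols underlies \cite{Grubb}.

\section{Proof of Proposition \ref{prop}}\label{sec4}

Let $X_t$ be the L\'evy process with $\E e^{i\xi\cdot X_t}=e^{-t\psi(\xi)}$. By \eqref{AC}, $\psi$ is positive away from the origin and tends to infinity at infinity. Since $\sqrt\psi$ is subadditive, we have $c\min(1,|\xi|^2)\le\psi(\xi)\le C(1+|\xi|^2)$.

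Throughout, $\eps=2^{-j}$ is small and $S_k=X_{k\eps}$. Given $\kappa>0$ with $\kappa\eps\le1/2$, put $\theta=1-\kappa\eps$. Let $N$ be independent of $X$, with $\PP(N=k)=\kappa\eps\,\theta^k$ for $k\ge0$, and let $R=\max_{k\le N}|S_k|$. Removing the jumps larger than $1$ and using Doob's inequality, we find
\begin{equation}\label{R}
\E\min(R^2,1)\le C\,\E[\eps N]\le C/\kappa.
\end{equation}
Constants never depend on $\eps$ or $\kappa$ unless this is indicated.

For an open set $D$, define a measure on finite paths starting at $0$ by
\[Q^D_\kappa[\Phi]=\sqrt{\kappa\eps}\,\sum_{k\ge0}\theta^k\,\E\bigl[\Phi(S_0,\dots,S_k);\ S_1,\dots,S_k\in D\bigr].\]
We write $q_\kappa^D$ for its total mass, and $\omega_*$ for the last point of a path $\omega$. The measure $Q^D_\kappa$ increases with $D$, and $\kappa^{-1/2}Q_\kappa^D$ decreases with $\kappa$.

For $0\le j\le N$, consider the two halves of the walk as seen from $S_j$:
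\[\omega^{j,-}=(S_{j-i}-S_j)_{0\le i\le j},\qquad\omega^{j,+}=(S_{j+i}-S_j)_{0\le i\le N-j}.\]
The increments are independent and symmetric, and $\PP(N=j+l)=\kappa\eps\,\theta^j\theta^l$. Hence, for $\Phi,\Psi\ge0$,
\begin{equation}\label{split}
\E\sum_{j=0}^N\Phi(\omega^{j,-})\Psi(\omega^{j,+})\,1_{\{S_i-S_j\in D\text{ for all }i\le N,\ i\ne j\}}=Q^D_\kappa[\Phi]\,Q^D_\kappa[\Psi].
\end{equation}

We first apply this to a half-space. For a unit vector $\nu$, let $h(y)=-y\cdot\nu$ and $H=\{h>0\}$.

\begin{lem}\label{half}
We have $q^H_\kappa=1$. If $j\le N$ minimizes $h(S_j)$, then $\omega^{j,-}$ and $\omega^{j,+}$ are independent with law $Q^H_\kappa$. As $\eps\to0$, the law of $\omega_*$ under $Q_\kappa^H$ converges weakly to that of a random vector $W_\kappa$ with
\begin{equation}\label{W}
\E e^{i\xi\cdot W_\kappa}=\exp\int_0^\infty\E\bigl[e^{i\xi\cdot X_t}-1;\,X_t\in H\bigr]e^{-\kappa t}\,\frac{dt}t.
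\end{equation}
The variable $Y_\kappa=h(W_\kappa)$ is a.s.\ positive, and its law has no atoms.
\end{lem}

\begin{proof}
By \eqref{AC} the minimizing index is a.s.\ unique. So for $D=H$ exactly one indicator in \eqref{split} is nonzero, which gives the first two claims.

Let $U=\sum_{k\ge0}\theta^k\,\PP(S_k\in\cdot\,;S_1,\dots,S_k\in H)$, and let $\check U$ be its reflection through the origin. Since $S_N=\omega_*^{j,+}-\omega_*^{j,-}$, we have $(\delta_0-\theta p_\eps)^{-1}=U*\check U$. Take logarithms as power series in $\theta$. The coefficients of $\log U$ are carried by $H$, and those of $\log\check U$ by $-H$. Hence $\log U=\sum_{k\ge1}k^{-1}\theta^k1_Hp_{k\eps}$, and
\[Q^H_\kappa[e^{i\xi\cdot\omega_*}]=\exp\sum_{k\ge1}\frac{\theta^k}k\,\E\bigl[e^{i\xi\cdot S_k}-1;\,S_k\in H\bigr].\]
The expectation in \eqref{W} is continuous for $t>0$, and it is $O(\sqrt t)$. So these Riemann sums converge to the integral in \eqref{W}. Finally, $Y_\kappa\ge0$ is infinitely divisible, and its L\'evy measure has mass $\int_0^\infty e^{-\kappa t}\frac{dt}{2t}=\infty$. It therefore has no atoms \cite[Theorem 27.4]{Sato}.
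\end{proof}

At a point $z\in\pO$ where the normal exists, $h$, $H$ and $W_\kappa$ always refer to $\nu=\nu(z)$. We choose a convex set $A_z$ and a set $D_z$ with
\[A_z\subset(\Omega-z)\cap H,\qquad(\Omega-z)\cup H\subset D_z.\]
Under (H1) we take $A_z=\Omega-z$ and $D_z=H$. Under (H2) we take $A_z=B_{r_0}(-r_0\nu)$ and $D_z=\R^n\setminus\overline{B_{r_0}(r_0\nu)}$, with $r_0$ small.

\begin{lem}\label{geom}
There is $\kappa_0$ such that, for all $\kappa\ge\kappa_0$, $M\ge1$ and $r>0$,
\[\int_\pO\bigl(q_\kappa^{D_z}-q_\kappa^{A_z/M}\bigr)dS\le\frac{C_M}{\sqrt\kappa},\qquad q^{D_z}_\kappa\le2,\qquad Q^{D_z}_\kappa\bigl(|\omega_*|>r\bigr)\le\frac{C_r}\kappa.\]
\end{lem}

\begin{proof}
Let $O$ be a bounded convex open set or the complement of a closed ball, and set $O_N=\bigcap_{i\le N}(O-S_i)$. By \eqref{AC} and Fubini's theorem, a.s.\ the set of $z\in\partial O$ with $z+S_i-S_j\in\partial O$ for some $i\neq j$ is $\mathcal H^{n-1}$-null. Thus, up to a null set, $\partial O_N$ is the disjoint union over $j\le N$ of the sets
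\[\{z-S_j:\ z\in\partial O,\ S_i-S_j\in O-z\ \text{ for all }i\le N,\ i\ne j\}.\]
Integrating \eqref{split} in $z$, we obtain
\begin{equation}\label{per}
\int_{\partial O}\bigl(q_\kappa^{O-z}\bigr)^2dS=\E\,\mathcal H^{n-1}(\partial O_N).
\end{equation}
Since $|\omega_*^{j,+}|\le2R$, we obtain in the same way
\begin{equation}\label{per2}
\int_{\partial O}q_\kappa^{O-z}\,Q_\kappa^{O-z}\bigl(|\omega_*|>r\bigr)\,dS\le\E\bigl[\mathcal H^{n-1}(\partial O_N);\,R>r/2\bigr].
\end{equation}

Let $O$ be convex, say with $B_\rho\subset O$. If $R<\rho$, then $O_N$ is convex and contains $(1-R/\rho)O$. Perimeter is monotone among convex sets, so
\[\mathcal H^{n-1}(\partial O_N)\ge\bigl(1-C\min(R,1)\bigr)\mathcal H^{n-1}(\partial O).\]
Also $q_\kappa^{O-z}\le1$, by Lemma \ref{half}. Hence \eqref{per} and \eqref{R} give
\begin{equation}\label{conv}
\int_{\partial O}\bigl(1-q_\kappa^{O-z}\bigr)dS\le C_O\,\kappa^{-1/2}.
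\end{equation}
Under (H1), take $O=\Omega/M$, and note that $Q^H_\kappa(|\omega_*|>r)\le\PP(R>r/2)\le C_r/\kappa$. This proves the lemma in that case.

Under (H2), none of the quantities depends on $z$. Taking for $O$ a ball in \eqref{conv}, we get $q_\kappa^{A_z/M}\ge1-C_M\kappa^{-1/2}$. Now let $O=\R^n\setminus\overline{B_{r_0}}$. The complement $\Sigma$ of $O_N$ is a union of balls of radius $r_0$. Join each center to the part of $\partial\Sigma$ lying on its sphere. These cones lie in different Voronoi cells, which gives the known inequality
\[\mathcal H^{n-1}(\partial O_N)\le\frac n{r_0}|\Sigma|.\]
Let $m$ be the number of successive displacements of length at least $1$ that the walk makes up to time $N$. Then $|\Sigma|\le|B_{r_0}|+C\min(R,1)+Cm$. By the strong Markov property and the lack of memory of $N$, we have $\PP(m\ge l)=\PP(R\ge1)^l$. So $\E m\le C/\kappa$ for large $\kappa$.

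Now \eqref{per} gives $q^{D_z}_\kappa\le1+C\kappa^{-1/2}$. Since $q_\kappa^{D_z}\ge1$, the last estimate of the lemma follows from \eqref{per2}.
\end{proof}

We extend $g$ by zero outside $\Omega$, and put $\tau_x=\min\{k\ge1:x+S_k\notin\Omega\}$. Choose $t_0\in\mathbb N$ with $\sup_x\PP(x+X_{t_0}\in\Omega)\le1/2$. This is possible because $\|p_t*\phi\|_\infty\le C\int e^{-t\psi}|\hat\phi|\to0$ for $\phi\in C_c^\infty$. Then
\begin{equation}\label{tail}
\PP(\tau_x>k+t_0/\eps)\le\tfrac12\,\PP(\tau_x>k).
\end{equation}
So \eqref{disc} has a unique bounded solution $u_\eps=G_\eps g$, and $\|u_\eps\|_\infty\le2t_0\|g\|_\infty$. For $x\in\Omega$ and $z\in\pO$,
\[u_\eps(x)=\eps\,\E\sum_{0\le k<\tau_x}g(x+S_k),\qquad\gamma_\eps g(z)=\sqrt\eps\,\E\sum_{1\le k<\tau_z}g(z+S_k).\]
The Markov property at time $N$ gives
\begin{align}
u_\eps(x)&=\E\bigl[(u_\eps+\theta\kappa^{-1}g)(x+S_N);\ N<\tau_x\bigr],\label{M1}\\
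\gamma_\eps g(z)&=Q^{\Omega-z}_\kappa\bigl[(\theta^{-1}\kappa^{1/2}u_\eps+\kappa^{-1/2}g)(z+\omega_*)\bigr].\label{M2}
\end{align}

\begin{lem}\label{unif}
We have $|\gamma_\eps g|\le C\|g\|_\infty$. The problem $Lu=g$ in $\Omega$ has a unique solution $u=Gg$. It is continuous in $\R^n$, and $u_\eps\to u$ uniformly. With $\psi_\eps=(1-e^{-\eps\psi})/\eps$,
\begin{equation}\label{strong}
\sqrt{\psi_\eps}\,\hat u_\eps\to\sqrt\psi\,\hat u\qquad\text{in }L^2(\R^n).
\end{equation}
Moreover, $G$ extends to a compact operator on $L^1(\Omega)$.
\end{lem}

\begin{proof}
Assume $|g|\le1$. For every $z\in\pO$ we have $q^{\Omega-z}_{\kappa_0}\le2$; under (H1), use any supporting half-space. By \eqref{tail},
\[\sqrt\eps\,\E\tau_z\le2\sqrt\eps\sum_{k<t_0/\eps}\PP(\tau_z>k)\le Cq_{\kappa_0}^{\Omega-z}\le C.\]
This proves the first claim.

The dyadic time grids are nested, so $|u_\eps|\le G_\eps1\le G_{\eps'}1$ for $\eps\le\eps'$. By \eqref{disc}, $G_{\eps'}1$ extends continuously from $\Omega$ to $\overline\Omega$, with boundary values at most $C\sqrt{\eps'}$. Thus $u_\eps(x)\to0$ as $\eps+d(x)\to0$. In the interior, for dyadic $t\ge\eps$, the Markov property gives
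\[|u_\eps(x)-p_t*u_\eps(x)|\le t+C\,\PP\Bigl(\sup_{s\le t}|X_s|\ge d(x)\Bigr).\]
For fixed $t$ the functions $p_t*u_\eps$ are equicontinuous, because $p_t\in L^1$. Hence every sequence $\eps\to0$ has a subsequence along which $u_\eps$ converges uniformly. The limit $u$ has a modulus of continuity independent of $g$.

Equation \eqref{disc} says that $\int\psi_\eps\hat u_\eps\overline{\hat\varphi}=\int g\varphi$ for all $\varphi\in L^2(\Omega)$. Taking $\varphi=u_\eps$, we see that \eqref{strong} holds weakly. Since $\psi_\eps\uparrow\psi$, it follows that $u\in H_\Omega$ and $Lu=g$. The solution is unique because $\psi>0$ a.e., so the whole sequence converges. The norms in \eqref{strong} converge as well, since $\int gu_\eps\to\int gu=\mathcal E(u,u)$.

Finally, $G$ is symmetric, and it is compact on $L^\infty(\Omega)$ by the common modulus of continuity. By duality and Schauder's theorem it is compact on $L^1(\Omega)$.
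\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Only the convergence of $\gamma_\eps g$ remains to be shown. Set
\[e_{\kappa,\eps}(z)=\sqrt\kappa\,\bigl(Q_\kappa^{D_z}-Q_\kappa^{A_z/2}\bigr)\bigl[|u_\eps(z+\omega_*)|\bigr].\]
We separate the paths with $|\omega_*|\le r$ from the others. By Lemma \ref{geom},
\[\int_\pO e_{\kappa,\eps}\,dS\le C\sup_{\{d\le r\}}|u_\eps|+C_r\kappa^{-1/2}\|g\|_\infty.\]
Since $r$ is arbitrary, Lemma \ref{unif} gives
\begin{equation}\label{e}
\lim_{\kappa\to\infty}\limsup_{\eps\to0}\|e_{\kappa,\eps}\|_{L^1(\pO)}=0.
\end{equation}
Both $\Omega-z$ and $H$ lie between $A_z/2$ and $D_z$. So \eqref{M2} yields
\[\Bigl|\theta\gamma_\eps g(z)-\sqrt\kappa\,Q^H_\kappa[u_\eps(z+\omega_*)]\Bigr|\le e_{\kappa,\eps}(z)+2\kappa^{-1/2}\|g\|_\infty.\]
Fix $\kappa$ and let $\eps\to0$. By Lemmas \ref{half} and \ref{unif}, $\sqrt\kappa\,Q^H_\kappa[u_\eps(z+\omega_*)]$ converges boundedly to $\sqrt\kappa\,\E u(z+W_\kappa)$. With \eqref{e}, this shows that $\gamma_\eps g$ is a Cauchy sequence in $L^1(\pO)$. It also shows that its limit satisfies
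\begin{equation}\label{Gamma}
\gamma g(z)=\lim_{\kappa\to\infty}\sqrt\kappa\,\E u(z+W_\kappa)\qquad\text{in }L^1(\pO).
\end{equation}
\end{proof}

The map $\gamma$ is linear and preserves positivity.

\section{Proof of Theorems \ref{thA} and \ref{thC}}\label{sec5}

We start with the identities for \eqref{disc}. In dimension one, the first is a form of the classical Krein--Sobolev formula for convolution equations on an interval.

\begin{lem}\label{lemdisc}
Let $g\in W^{1,1}(\Omega)\cap L^\infty(\Omega)$. Then $u_\eps=G_\eps g\in W^{1,1}(\Omega)$, and for all $\varphi\in L^\infty(\Omega)$,
\begin{equation}\label{d1}
\int_\Omega\varphi\nabla u_\eps=\int_\Omega(G_\eps\varphi)\nabla g-\int_\pO(\gamma_\eps g+\sqrt\eps\,g)\,\gamma_\eps\varphi\;\nu\,dS.
\end{equation}
If \eqref{S} holds, then
\begin{multline}\label{d2}
2\int_\Omega g\,(x\cdot\nabla u_\eps)=\int_{\R^n}\bigl(e^{-\eps\psi}\,\xi\cdot\nabla\psi-n\psi_\eps\bigr)|\hat u_\eps|^2\\
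-\int_\pO\bigl((\gamma_\eps g)^2-\eps g^2\bigr)(x\cdot\nu)\,dS.
\end{multline}
\end{lem}

\begin{proof}
For $w$ defined in $\Omega$, let $Pw$ be the restriction to $\Omega$ of $p_\eps*(1_\Omega w)$. If $w\in W^{1,1}(\Omega)$, then $1_\Omega w$ has gradient $1_\Omega\nabla w\,dx-w\nu\,dS$. Hence
\[\nabla Pw=P\nabla w-p_\eps*(w\nu\,dS)\qquad\text{in }\Omega.\]
By \eqref{tail} and duality, the norms of $P^k$ on $L^\infty(\Omega)$ and on $L^1(\Omega)$ decay geometrically. Iterating the last formula, we see that $u_\eps=\eps\sum_kP^kg$ converges in $W^{1,1}(\Omega)$, and that
\[(I-P)\nabla u_\eps=\eps\nabla g-p_\eps*(u_\eps\nu\,dS).\]
The inner trace of $u_\eps$ is $\eps g+\sqrt\eps\,\gamma_\eps g$. Multiplying by $\eps^{-1}G_\eps\varphi$ and integrating gives \eqref{d1}.

Next, let $w=u_\eps\in BV(\R^n)$, $w_\lambda(x)=w(\lambda x)$, and $b=p_\eps*w$. Consider
\[I_\lambda=\int_{\R^n}w_\lambda\,(p_\eps*w_\lambda)=\lambda^{-n}\int_{\R^n}e^{-\eps\psi(\lambda\xi)}|\hat w|^2.\]
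As $\lambda\to1$, the quotient $(w_\lambda-w)/(\lambda-1)$ tends to $x\cdot Dw$ weakly as measures, and $p_\eps*w_\lambda\to b$ uniformly. On the Fourier side we may differentiate under the integral, by \eqref{S}. The two expressions for the derivative of $I_\lambda$ at $\lambda=1$ give
\[2\int_\Omega b\,(x\cdot\nabla w)-2\int_\pO bw\,(x\cdot\nu)=-n\int_\Omega bw-\eps\int_{\R^n}e^{-\eps\psi}(\xi\cdot\nabla\psi)|\hat w|^2.\]
Subtract this from $2\int_\Omega w\,(x\cdot\nabla w)-\int_\pO w^2(x\cdot\nu)=-n\int_\Omega w^2$, and divide by $\eps$. Since $w-b=\eps g$ in $\Omega$, and $w^2-2bw=\eps^2g^2-\eps(\gamma_\eps g)^2$ on $\pO$, we obtain \eqref{d2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
Let $g=Lu$. By Proposition \ref{prop}, the right hand side of \eqref{d1} converges for every $\varphi\in L^\infty(\Omega)$. Since $L^1$ is weakly sequentially complete, $\nabla u_\eps$ converges weakly in $L^1(\Omega)$. The jump of $u_\eps$ across $\pO$ is $O(\sqrt\eps)$. Hence $u\in W^{1,1}(\R^n)$, and
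\begin{equation}\label{grad}
\int_\Omega\varphi\nabla u=\int_\Omega(G\varphi)\nabla g-\int_\pO\gamma g\,\gamma\varphi\;\nu\,dS\qquad\text{for all }\varphi\in L^\infty(\Omega).
\end{equation}
Likewise $v\in W^{1,1}(\R^n)$. Taking $\varphi=Lv$ and using $\int_\Omega v\nabla g=-\int_\Omega g\nabla v$, we get \eqref{ibp}.

To prove \eqref{dil}, let $\eps\to0$ in \eqref{d2}. The boundary integral converges by Proposition \ref{prop}. The Fourier integral converges by \eqref{strong} and dominated convergence, because $e^{-\eps\psi}|\xi\cdot\nabla\psi|\le C(1+\psi_\eps)$.
\end{proof}

To apply this to \eqref{pb} we need to know that $f(x,u)\in W^{1,1}(\Omega)$. The operator may gain no H\"older regularity at all, so we argue by compactness.

\begin{lem}\label{W11}
Assume \eqref{AC}, \eqref{f}, and {\rm(H1)} or {\rm(H2)}. Then every bounded solution of \eqref{pb} belongs to $C(\R^n)\cap W^{1,1}(\R^n)$.
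\end{lem}

\begin{proof}
Continuity follows from Lemma \ref{unif}. The functionals $\varphi\mapsto\int_\pO\gamma_\eps\varphi$ have densities in $L^1(\Omega)$, and they converge for each $\varphi\in L^\infty(\Omega)$. So $\int_\pO\gamma\varphi=\int_\Omega\beta\varphi$ for some $0\le\beta\in L^1(\Omega)$, which we extend by zero. By \eqref{grad},
\[|\nabla Gg-G\nabla g|\le C\|g\|_\infty\,\beta\qquad\text{for bounded }g\in C^\infty(\R^n).\]
Let $T_yg=g(\cdot+y)$. Integrating the derivative of $s\mapsto T_{sy}GT_{(1-s)y}g$, we find
\[|T_yGg-GT_yg|\le C|y|\,\|g\|_\infty\int_0^1T_{sy}\beta\,ds.\]
By approximation, this holds for all bounded continuous $g$.

Extend $f$ from $\overline\Omega\times[-\|u\|_\infty,\|u\|_\infty]$ to a bounded Lipschitz function, and take $g=f(\cdot,u)$. For $0<|y|\le1$, the quotient $w_y=(T_yu-u)/|y|$ then satisfies
\[w_y=G\varphi_y+r_y,\qquad|\varphi_y|\le C(1+|w_y|),\]
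where the family $r_y$ is bounded in $L^1$ and equi-integrable.

Suppose that $\|w_y\|_{L^1}\to\infty$ along a sequence. Since $G$ is compact on $L^1$, a subsequence of $w_y/\|w_y\|_{L^1}$ converges in $L^1$ to a function of norm one. But it tends to zero in distributions, which is a contradiction. So $w_y$ is bounded in $L^1$. By the compactness of $G$ again, it is equi-integrable. Therefore $u\in W^{1,1}(\R^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
By Lemma \ref{W11} we may use \eqref{dil}. It remains to note that $\int\psi|\hat u|^2=\int_\Omega uf(x,u)$, and that
\[\int_\Omega(x\cdot\nabla u)f(x,u)=-\int_\Omega\{nF(x,u)+x\cdot F_x(x,u)\}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $\lambda\in(1,2)$, let $u_\lambda(x)=u(\lambda x)$ and $w=u_\lambda-u\in H_\Omega$. Testing the equation with $w$ and using Taylor's formula, we get
\[\mathcal E(w,w)\le\mathcal E(u_\lambda,u_\lambda)-\mathcal E(u,u)-2\int_\Omega\{F(x,u_\lambda)-F(x,u)\}+C\|w\|_{L^2}^2.\]
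Since $\hat u$ is smooth and $\psi\to\infty$, for every $\delta>0$ we have $\|w\|_{L^2}^2\le\delta\mathcal E(w,w)+C_\delta(\lambda-1)^2$. We absorb the last term and change variables, to find
\begin{multline*}
0\le\int_{\R^n}\bigl(\lambda^{-n}\psi(\lambda\xi)-\psi(\xi)\bigr)|\hat u|^2\\
-2\int_\Omega\{\lambda^{-n}F(x/\lambda,u)-F(x,u)\}+C(\lambda-1)^2.
\end{multline*}
The function $\lambda^{-\sigma}\psi(\lambda\xi)$ is monotone in $\lambda$, so $\xi\cdot\nabla\psi$ exists a.e. Divide by $\lambda-1$ and let $\lambda\downarrow1$. Fatou's lemma gives
\[0\le\int_{\R^n}(\sigma\psi-\xi\cdot\nabla\psi)|\hat u|^2\le\int_\Omega\bigl\{2nF+2x\cdot F_x-(n-\sigma)uf\bigr\}\le0.\]
This proves (a). It also proves (b), since $\hat u$ is analytic.

In case (c), the left hand side of \eqref{poh} is nonpositive. Also $x\cdot\nu\ge0$, and this function is positive on a set of positive measure. By Theorem \ref{thB}(d), proved below, $f(x,u)\equiv0$. Hence $u\equiv0$.
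\end{proof}

\section{Proof of Theorem \ref{thB}}\label{sec6}

We write $V=V_\nu$, and set
\[V_{\kappa,\eps}(t)=\kappa^{-1/2}Q^H_\kappa\bigl(h(\omega_*)<t\bigr),\qquad V_{\kappa,0}(t)=\kappa^{-1/2}\,\PP(Y_\kappa<t).\]
By Lemma \ref{half} and symmetry, $V_{\kappa,\eps}(t)\to V_{\kappa,0}(t)$ as $\eps\to0$, and
\begin{equation}\label{surv}
\sqrt\kappa\,V_{\kappa,\eps}(t)=\PP\Bigl(\min_{k\le N}h(S_k)>-t\Bigr)=\PP\Bigl(\max_{k\le N}h(S_k)<t\Bigr).
\end{equation}

\begin{lem}\label{lemV}
The function $V$ is subadditive, and
\begin{equation}\label{V1}
V-\sqrt\kappa\,V^2\le V_{\kappa,0}\le V,\qquad\sqrt\kappa\,\E V(Y_\kappa)\le1.
\end{equation}
Moreover, $\inf_\nu V_\nu(t)>0$ for $t>0$, and $\sup_\nu V_\nu(t)\to0$ as $t\to0$.
\end{lem}

\begin{proof}
We have $\E e^{-\lambda|h(X_t)|}=\frac2\pi\int_0^\infty e^{-t\psi(\lambda\tau\nu)}(1+\tau^2)^{-1}d\tau$. By \eqref{W} and Frullani's integral, $V_{\kappa,0}$ satisfies \eqref{V} with $\kappa+\psi$ in place of $\psi$. Hence $V_{\kappa,0}\uparrow V$ as $\kappa\downarrow0$.

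Let $\mathcal R$ be the set of times $k\ge0$ such that $h(S_k)<t$ and $h(S_k)>h(S_j)$ for all $j<k$. Reversing the order of the increments, we get
\[V_{\kappa,\eps}(t)=\sqrt\eps\;\E\sum_{k\in\mathcal R}\theta^k.\]
Subadditivity follows from the strong Markov property. It implies that $V(t)$ is comparable to the quantity \eqref{V} at $\lambda=1/t$, and this gives the last two claims.

Let $\kappa'<\kappa$, with corresponding $\theta'$ and an independent time $N'$. We have $\theta'^k-\theta^k\le\theta'^k\,\PP(N<k)$. Apply the strong Markov property at the first element of $\mathcal R$ after $N$, and use \eqref{surv}. This gives
\[V_{\kappa',\eps}(t)-V_{\kappa,\eps}(t)\le\sqrt\eps\;\E\sum_{k\in\mathcal R,\ k>N}\theta'^k\le\sqrt\kappa\,V_{\kappa,\eps}(t)\,V_{\kappa',\eps}(t).\]
Similarly, by \eqref{surv},
\[Q^H_\kappa\bigl[\sqrt{\kappa'}\,V_{\kappa',\eps}(h(\omega_*))\bigr]\le\frac{\PP(S_1,\dots,S_{N+N'}\in H)}{\sqrt{\kappa\eps}}\le\frac{\sqrt{\kappa'\eps}}{\sqrt{\kappa\eps}}.\]
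Letting $\eps\to0$ and then $\kappa'\to0$ in both inequalities, we obtain \eqref{V1}.
\end{proof}

The next two lemmas give the lower and upper bounds needed for part (c).

\begin{lem}\label{lower}
In the setting of Theorem \ref{thB}(c), let $0\le g\le1$, $u=Gg$, and $\eta\in(0,1/2)$. Then
\[\lim_{t\to0}\int_\pO\left(\gamma g(z)-\frac{u(z-t\nu)}{V((1-\eta)t)}\right)_+dS=0.\]
\end{lem}

\begin{proof}
We may take for $A_z$ the interior ball $\{|y|^2<2r_0h(y)\}$ in both cases. Indeed, in the uniformly convex case this ball contains $(\Omega-z)/M_0$ for a fixed $M_0$, so Lemma \ref{geom} and \eqref{e} remain valid.

Let $M=8/\eta$, $t<r_0\eta/4$, $t'=(1-\eta)t$, and $x=z-t\nu$. Split the walk into $\omega^-$ and $\omega^+$ at the minimum of $h$. Put $m=-t\nu-\omega_*^-$. The points $x+S_k$ with $k\le N$ are then the points $z+m+\omega_i^\pm$.

Suppose that, after their initial point, $\omega^-$ stays in $A_z/M$ and $\omega^+$ stays in $A_z/2$. Suppose also that $h(\omega_*^-)<t'$. Then
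\[h(m)>\eta t,\qquad|m|^2\le2t^2+4r_0t/M<r_0\eta t.\]
Thus $m\in A_z/2$. By convexity the whole walk stays in $z+A_z\subset\Omega$. From \eqref{M1} and Lemma \ref{half} we deduce $u_\eps(x)/V(t')\ge ab$, where
\[a=\frac{Q_\kappa^{A_z/M}(h(\omega_*)<t')}{\sqrt\kappa\,V(t')},\qquad b=\inf_{|m|^2\le r_0t}\sqrt\kappa\,Q_\kappa^{A_z/2}[u_\eps(z+m+\omega_*)].\]
We let first $\eps\to0$, then $t\to0$, and then $\kappa\to\infty$. By \eqref{e}, \eqref{Gamma}, and the uniform continuity of $u$, we have $b\to\gamma g$ in $L^1(\pO)$.

To estimate $a$, let $\mu=\mu(z,t)$ be the power of $2$ with $\mu\le V(t')^{-3/2}<2\mu$. It tends to infinity as $t\to0$, uniformly in $z$. Once $\mu\ge\kappa$, the monotonicity of $\kappa^{-1/2}Q_\kappa^D$ gives
\[a\ge\frac{V_{\mu,\eps}(t')}{V(t')}-2\mu^{1/6}\bigl(1-q_\mu^{A_z/M}\bigr).\]
By \eqref{V1}, the limit of the first term as $\eps\to0$ is at least $1-V(t')^{1/4}$. By Lemma \ref{geom}, the integral over $\pO$ of the subtracted term is at most $C_M\sum\mu^{-1/3}$, where the sum runs over the values taken by $\mu$. This tends to zero with $t$. Hence $(1-a)_+\to0$ in $L^1(\pO)$.

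The lemma follows, since $\gamma g-ab\le C(1-a)_++|\gamma g-b|$.
\end{proof}

\begin{lem}\label{upper}
Assume {\rm(H2)}, and let $w=G1$ and $\eta\in(0,1/2)$. Then, as $t\to0$,
\[\int_\pO w(z-t\nu)\,dS\le\bigl(1+o(1)\bigr)V((1+\eta)t)\int_\pO\gamma1\,dS.\]
\end{lem}

\begin{proof}
Let $\chi=1_{\{0<d<t\}}$, with $t$ small. We claim that $\|G_\eps\chi\|_\infty\le CV(t)^2$ for small $\eps$.

Take $\kappa=(4V(4t))^{-2}$. By \eqref{surv} and \eqref{R}, we have $4t\le R\le r_0/2$ with probability at least $1/3$. Let $y$ be the point of the walk with $|y|=R$. Its direction is uniformly distributed and independent of $R$. Let $0<d(x)<t$, and let $\nu$ be the normal at the boundary point nearest to $x$. If $4t\le|y|\le r_0/2$ and $y\cdot\nu\ge\frac34|y|$, then $x+y$ lies in the exterior ball at that point. Hence $\PP(N<\tau_x)\le1-c$, with $c=c(n)>0$.

By the strong Markov property, the supremum of $G_\eps\chi$ equals its supremum over $\{0<d<t\}$. So \eqref{M1} gives $\|G_\eps\chi\|_\infty\le(1-c)(\|G_\eps\chi\|_\infty+\kappa^{-1})$, and the claim follows.

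Let $M=1+1/\eta$. For $y\in A_z/M$ we have
\[d(z+y)\ge h(y)-\frac{|y|^2}{2r_0}\ge\frac{h(y)}{1+\eta}.\]
We now use \eqref{M2} with $\kappa=V(t)^{-3/2}$. Under (H2) the estimates of Lemma \ref{geom} hold pointwise, so
\[\gamma\chi\le V((1+\eta)t)+C_M\kappa^{-1}+C\sqrt\kappa\,V(t)^2=\bigl(1+o(1)\bigr)V((1+\eta)t).\]

Finally, take the $i$-th component of \eqref{grad} with $g=1$ and $\varphi=\chi\,\partial_id$, and sum in $i$. Since $\gamma$ preserves positivity, we get
\[\int_{\{d=t\}}w\,dS-\int_{\{0<d<t\}}w\,\Delta d=\int_\Omega\chi\,\nabla d\cdot\nabla w\le\int_\pO\gamma1\,\gamma\chi\,dS.\]
As $\Delta d$ is bounded near $\pO$, Gronwall's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
By linearity we may assume $0\le g\le1$. Continuity was proved in Lemma \ref{unif}.

(a) Assume (H1). Let $x\in\Omega$ and $t=h(x-z)$. A walk that stays in $\Omega$ also stays in $z+H$. Thus, by \eqref{M1} and Lemma \ref{half},
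\begin{equation}\label{up}
u(x)\le\E\bigl[u(x-W'_\kappa+W_\kappa)+\kappa^{-1};\ h(W'_\kappa)<t\bigr],
\end{equation}
where $W'_\kappa$ is an independent copy of $W_\kappa$. Taking $\kappa=1$ gives $u(x)\le CV(t)$.

Under (H2), apply Lemma \ref{upper} to an annulus with inner radius $r_0$ and large outer radius. There $G1$ is radial, so it is at most $CV(d)$. Comparison with this function at each $z\in\pO$ gives (a).

(b) Fix $\kappa$ and $r>0$. For $\mu\ge\max(\kappa,\kappa_0)$, monotonicity in $\kappa$ and Lemma \ref{geom} give
\[\kappa^{-1/2}\,\PP(Y_\kappa<t,\ |W_\kappa|\le r)\ge V_{\mu,0}(t)-C_r\mu^{-3/2}.\]
Choose $\mu=1/V(t)$ and use \eqref{V1}. We find that $\PP(Y_\kappa<t,\ |W_\kappa|>r)=o(V(t))$ as $t\to0$.

Let $\ell(z)$ be the upper limit in (b). Since $r$ is arbitrary and $u$ is uniformly continuous, \eqref{up} implies
\[\ell(z)\le\sqrt\kappa\,\E u(z+W_\kappa)+\kappa^{-1/2}.\]
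Conversely, given $\delta>0$, there is $r>0$ such that $u(z+y)\le(\ell(z)+\delta)V(h(y))$ for $y\in H$ with $|y|\le r$. By \eqref{V1} and Lemma \ref{geom},
\[\sqrt\kappa\,\E u(z+W_\kappa)\le\ell(z)+\delta+C_r\kappa^{-1/2}.\]
Letting $\kappa\to\infty$ and using \eqref{Gamma}, we conclude that $\ell=\gamma g$ a.e.

(c) Put
\[\rho_g=\frac{u(z-t\nu)}{V(t)}-\gamma g(z),\qquad\Lambda_\eta(t)=\int_\pO\frac{V((1+\eta)t)-V((1-\eta)t)}{V(t)}\,dS.\]
By Lemma \ref{lower}, $\int_\pO(\rho_g)_-\le C\Lambda_\eta(t)+o(1)$ as $t\to0$.

In the convex case, $\int_\pO(\rho_g)_+\to0$ by (a), (b), and dominated convergence. Under (H2), Lemma \ref{upper} gives $\int_\pO(\rho_g+\rho_{1-g})\le C\Lambda_\eta(t)+o(1)$, and Lemma \ref{lower} applies also to $1-g$. In both cases,
\[\int_\pO|\rho_g|\,dS\le C\Lambda_\eta(t)+o(1).\]
Since $V$ is monotone and subadditive, a change of variables gives
\[\int_{r/2}^r\bigl\{V((1+\eta)t)-V((1-\eta)t)\bigr\}dt\le C\eta\,rV(2r)\le C\eta\,rV(r/2).\]
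Hence $\int_0^r\Lambda_\eta\le C\eta r$. As $\eta$ is arbitrary, (c) follows.

(d) We first show that $u>0$ in $\Omega$. Given $x\in\Omega$, let $\phi$ be the density of $X_t$ restricted to the event $\{\sup_{s\le t}|X_s|<d(x)/2\}$. It is even, and it is nonzero for small dyadic $t$. So $\phi*\phi$ is bounded below by a positive constant near the origin.

The Markov property gives $u_\eps(x)\ge(\phi*\phi*u_\eps)(x)$, and the same inequality follows for $u$. Thus the zero set of $u$ is both open and closed in $\Omega$. It is empty because $g\not\equiv0$.

Let $Z=\{\gamma g=0\}\subset\pO$. By \eqref{M2}, for every $\delta>0$,
\[Q^H_\kappa\bigl[\min(1,u_\eps(z+\omega_*)/\delta)\bigr]\le\frac{\gamma_\eps g(z)}{\delta\sqrt\kappa}+1-q_\kappa^{A_z}.\]
Integrate over $Z$, and let $\eps\to0$ and then $\delta\to0$. By Lemma \ref{geom},
\[\int_Z\PP(z+W_\kappa\in\Omega)\,dS\le C\kappa^{-1/2}.\]
On the other hand, $W_\kappa\in H$ a.s. Also $H\cap\overline{A_z/2}\subset A_z$, since $A_z$ is convex and has tangent cone $H$ at the origin. Therefore, by Fatou's lemma,
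\[\int_\pO\PP(z+W_\kappa\notin\Omega)\,dS\le\liminf_{\eps\to0}\int_\pO\bigl(1-q_\kappa^{A_z/2}\bigr)dS\le C\kappa^{-1/2}.\]
Adding the last two inequalities and letting $\kappa\to\infty$, we find $\mathcal H^{n-1}(Z)=0$.
\end{proof}

\end{document}
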